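\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSh}{P}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cat}{\mathscr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\lex}{\mathrm{lex}}
\newcommand{\F}{\mathfrak F}
\newcommand{\N}{\mathbb N}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
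\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\title[A higher Giraud theorem via sites and locales]{A Giraud theorem for $\infty$-topoi and t-structures\\ via sites and locales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\infty$-topos is the $\infty$-category of sheaves on a small $\infty$-category with a Grothendieck topology. Neither hypercompletion nor any further localization is needed. This answers a question of Rezk. We deduce that every $\infty$-topos is a full subcategory, closed under limits and colimits, of the $\infty$-category of sheaves on a locale. As an application, every stable $\infty$-category with a Grothendieck t-structure embeds in the same way, and t-exactly, into sheaves of spectra on a locale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Giraud's theorem} identifies Grothendieck topoi, described by exactness axioms, with categories of sheaves on sites. The \emph{Gabriel-Popescu theorem} does the same for Grothendieck abelian categories and linear sites \cite{lowen}. Each theorem has two halves. The first says that the given category is a left exact localization of a category of presheaves. The second says that the localization can be described by a Grothendieck topology.

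The first half is known in higher category theory. An $\infty$-category satisfies the higher Giraud axioms exactly when it is an \emph{$\infty$-topos}, that is, an accessible left exact localization of a presheaf $\infty$-category \cite[Theorem 6.1.0.6]{HTT}. Its linear counterpart concerns \emph{t-structures}. It was proved by Lurie for prestable $\infty$-categories \cite[\S C.2]{SAG} and, by means of derived injectives, by Genovese and Ramos Gonz\'alez for dg-categories \cite{GRG}. The latter authors point to a theory of derived sites as a next step.

The second half breaks down for a given presentation. A left exact localization of a presheaf $\infty$-category is a sheafification followed by a \emph{cotopological} localization, which inverts only $\infty$-connective maps and which covering sieves do not detect \cite[\S6.5.2]{HTT}. For hypercomplete $\infty$-topoi one can absorb the second step by working with hypersheaves \cite{TV}. That device does not apply to parametrized spectra or to $n$-excisive functors. It remained possible that a different presentation would make the second step unnecessary. Rezk \cite{rezk} asked whether there is an $\infty$-topos which is not the $\infty$-category of sheaves on any site, and we know of no earlier answer. We show that there is none.

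We then extend a second classical result. Every Grothendieck topos is covered by a \emph{locale}, by a theorem of Diaconescu \cite[\S IX.9]{MM}, and Joyal and Moerdijk showed that the cover can be taken connected, locally connected and acyclic \cite{JM}. For $\infty$-topoi there are Boolean covers \cite[\S A.4]{SAG}, but they invert all $\infty$-connective maps and so are conservative only in the hypercomplete case. We construct, for every $\infty$-topos, a localic cover whose inverse image functor is fully faithful and preserves limits.

Several of our tools adapt known ideas. Lax limits are used to study filtered limits of topoi in \cite[Expos\'e VI]{SGA4} and \cite[\S6.3.3]{HTT}; see \cite[\S C.3.3]{SAG} for the prestable analogue. We use the symmetric topos of Bunge and Carboni \cite{BC}, in the free case treated in \cite{AL}. Our subdivision of an $\infty$-category combines Diaconescu's cover with Joyal's theorem on the category of simplices \cite{stevenson}. Finally, we handle uncountably many relations in countably many steps by a generic enumeration, modelled on the one in \cite{JM}.

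The sites we construct need not have finite limits, and we do not claim that they are subcanonical. Our result on t-structures is linear over the sphere spectrum, so it does not keep track of the base ring of a dg-category.

\subsection*{Structure of the paper}
In \S\ref{sec:prelim} we list the results that we quote and develop three tools: lax limits of presheaf categories (\S\ref{subsec:lax}), a subdivision of $\infty$-categories by posets (\S\ref{subsec:subdivision}), and a local criterion for invertibility which holds without hypercompleteness (\S\ref{subsec:local}). In \S\ref{sec:main} we prove the two main results.

\begin{theorem*}[Theorems \ref{thm:site} and \ref{thm:locale}]
Let $\cat X$ be an $\infty$-topos.
\begin{enumerate}
\item There are a small $\infty$-category $C$ and a Grothendieck topology $\tau$ on $C$ such that $\cat X\simeq\Sh(C,\tau)$.
\item There are a locale $\Lambda$ and a fully faithful functor $\cat X\to\Sh(\Lambda)$ which preserves all small limits and colimits.
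\end{enumerate}
\end{theorem*}

The proof starts from any presentation of $\cat X$ and refines it so that all its relations follow from coverings in the refinement (Proposition \ref{prop:invert}). This creates new relations, so we repeat the construction countably many times. In \S\ref{subsec:application} we apply the result to t-structures. In particular, each dg-category to which the theorem of \cite{GRG} applies is a full subcategory of sheaves of spectra on a locale, closed under limits, colimits and truncations (Theorem \ref{thm:tstructures}).

\section{Presheaf categories and tails}\label{sec:prelim}

From now on ``category'' means $\infty$-category, in the sense of \cite{HTT}. We write $\cat S$ for the category of spaces. For a small category $C$ we set $\PSh(C)=\Fun(C^\op,\cat S)$ and denote the representable presheaves by $h_c$. A presheaf is \emph{finite-valued} if each of its values is equivalent to a finite CW complex. Sheaves are those of \cite[\S6.2.2]{HTT} and are not required to satisfy hyperdescent. A poset is called \emph{contractible} if its nerve is weakly contractible.

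\subsection{Localizations}\label{subsec:loc}
A \emph{morphism} between presentable categories is a functor which preserves small colimits. A \emph{localization} is a morphism with a fully faithful right adjoint. Every localization is generated by a set of maps $\Sigma$, and a morphism factors through it exactly when it inverts $\Sigma$ \cite[\S5.5.4]{HTT}. We shall use the following facts.

\begin{enumerate}
\item[(F1)] Let $C$ be a small full subcategory of a presentable category $\cat P$. If the functors $\Map(c,-)$, for $c\in C$, preserve colimits and are jointly conservative, then $\cat P\simeq\PSh(C)$ \cite[\S5.1.6]{HTT}.
\item[(F2)] Let $\Sigma$ be a set of maps in an $\infty$-topos. The objects which are local for all base changes of the maps in $\Sigma$ and of their iterated diagonals form an accessible left exact localization. It is universal among left exact morphisms of $\infty$-topoi which invert $\Sigma$ \cite{ABFJ}.
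\item[(F3)] The left exact localizations of $\PSh(C)$ generated by monomorphisms are exactly the categories $\Sh(C,\tau)$ \cite[\S\S6.2.1--6.2.2]{HTT}.
\item[(F4)] Let $(C^\lex)^\op\subseteq\Fun(C,\cat S)$ be the closure of the corepresentable functors under finite colimits, and let $j\colon\PSh(C)\to\PSh(C^\lex)$ be the left Kan extension. For any $\infty$-topos $\cat Y$, composition with $j$ identifies left exact morphisms $\PSh(C^\lex)\to\cat Y$ with morphisms $\PSh(C)\to\cat Y$ \cite[Propositions 5.3.6.2 and 6.1.5.2]{HTT}.
\item[(F5)] Let $\Lambda$ be a locale with frame of opens $O$, and let $\cat Y$ be an $\infty$-topos. Left exact morphisms $\Sh(\Lambda)\to\cat Y$ correspond to frame maps from $O$ to the frame of subterminal objects of $\cat Y$ \cite[Proposition 6.2.3.20]{HTT}.
\end{enumerate}

\begin{lemma}\label{lem:sym}
The morphism $j$ of \textup{(F4)} preserves finite-valued presheaves. If $\lambda\colon\PSh(C)\to\cat X$ is a localization and $\cat X$ is an $\infty$-topos, then the left exact morphism $L$ with $Lj\simeq\lambda$ is a localization.
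\end{lemma}
\begin{proof}
The functor $j(h_c)\colon(C^\lex)^\op\to\cat S$ is evaluation at $c$, so it preserves finite colimits. Hence $jA$ preserves finite colimits for every presheaf $A$. Its restriction to $C^\op$ is $A$, which gives the first claim.

Write $L\simeq L'a$, where $a$ is the localization at all maps inverted by $L$. It exists and is left exact by \cite[Propositions 5.5.4.16 and 6.2.1.1]{HTT}, and $L'$ is conservative and left exact. Thus $aj$ inverts the same maps as $\lambda$, so $aj\simeq u\lambda$ for a morphism $u$ with $L'u\simeq\id$. As $L'$ is conservative and left exact, $u$ is left exact. By (F4), the equivalence $uLj\simeq aj$ gives $uL'a\simeq a$. Hence $uL'\simeq\id$, and $L'$ is an equivalence.
\end{proof}

\subsection{Tails}
A \emph{tail} of $C$ is a subterminal object $W$ of $\PSh(C)$. Equivalently, it is a full subcategory of $C$ which contains the source of any map whose target it contains. The presheaf $X\times W$ agrees with $X$ on $W$ and is empty elsewhere.

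We denote by $\PSh(C)_W$ the full subcategory of presheaves which are local for all the maps $X\times W\to X$. These are the presheaves right Kan extended from $W$, so $\PSh(C)_W\simeq\PSh(W)$.

\begin{definition}
A \emph{system of tails} on $C$ is a set $\F$ of tails which contains $C$ and is closed under finite intersections. We set $\PSh(C)_\F=\bigcap_{W\in\F}\PSh(C)_W$.

Given two systems $(C,\F)$ and $(C',\F')$, a morphism $t\colon\PSh(C)\to\PSh(C')$ is \emph{uniform} if for every $W\in\F$ there is $W'\in\F'$ such that $t(X\times W)\to t(X)$ is invertible on $W'$ for all $X$.
\end{definition}

The last condition says that the right adjoint of $t$ maps $\PSh(C')_{W'}$ into $\PSh(C)_W$. In particular, uniform morphisms compose.

\begin{remark}\label{rem:tails}
The diagonal of a monomorphism is invertible. So by (F2), $\PSh(C)_\F$ is the universal left exact localization which inverts $W\to1$ for all $W\in\F$. By (F3) it equals $\Sh(C,\tau)$, where $\tau$ is generated by the sieves $h_c\times W\subseteq h_c$.
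\end{remark}

\subsection{Lax limits}\label{subsec:lax}
Let $J$ be a small poset with finite joins. Let $(\cat P_i)_{i\in J}$ be a diagram of presheaf categories and morphisms $t_{ik}\colon\cat P_i\to\cat P_k$, for $i\leq k$, with right adjoints $g_{ik}$. We do not assume that the $t_{ik}$ are left exact.

The \emph{lax limit} $\cat L$ is the category of sections of the associated presentable fibration over $J$. An object $X$ consists of objects $X_i\in\cat P_i$ with coherent maps $t_{ik}X_i\to X_k$. The category $\cat L$ is presentable, and its limits and colimits are computed levelwise \cite[\S\S5.1.2 and 5.5.3]{HTT}. Evaluation at $i$ has a left adjoint $\iota_i$, given by $(\iota_iY)_k=t_{ik}Y$ if $k\geq i$ and by $(\iota_iY)_k=\emptyset$ otherwise.

\begin{proposition}\label{prop:lax}
\leavevmode
\begin{enumerate}
\item We have $\cat L\simeq\PSh(C)$, where $C\subseteq\cat L$ is spanned by the objects $\iota_ih_c$. The value of $X$ at $\iota_ih_c$ is $X_i(c)$.
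\item There are tails $V_i$ with $(V_i)_k=1$ for $k\geq i$ and $(V_i)_k=\emptyset$ otherwise. They form a system of tails $\F$, and $\cat L_\F$ is the limit of the $\cat P_i$ along the functors $g_{ik}$.
\item Let $\lambda_i\colon\cat P_i\to\cat X$ be a cocone of localizations, with $\cat X$ an $\infty$-topos. Then $\lambda(X)=\colim_i\lambda_i(X_i)$ defines a localization $\lambda\colon\cat L\to\cat X$ which inverts all maps $X\times V_i\to X$. It is left exact if all the $\lambda_i$ are.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from (F1).

There are no maps $\iota_lh_{c'}\to\iota_kh_c$ unless $l\geq k$. So the objects $\iota_kh_c$ with $k\geq i$ span a tail $V_i$, and $V_i\times V_l=V_{i\vee l}$. For $Y\in\cat P_i$ and $k=i\vee l$ we have $\iota_iY\times V_l\simeq\iota_kt_{ik}Y$. The objects $\iota_iY$ generate $\cat L$ under colimits. Hence $X\in\cat L_\F$ if and only if all the maps $X_i\to g_{ik}X_k$ are invertible. These are the cartesian sections, which proves (2).

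In (3), the functor $\lambda$ preserves colimits and $\lambda\iota_i\simeq\lambda_i$. So its right adjoint $r$ has as components the right adjoints $r_i$ of the $\lambda_i$. The counit $\lambda rY\to Y$ is the filtered colimit of the counits $\lambda_ir_iY\to Y$, hence it is invertible. The remaining claims hold because $\{k:k\geq i\}$ is cofinal in $J$ and filtered colimits are left exact in $\cat X$.
\end{proof}

\begin{remark}\label{rem:telescope}
Let $J=\N$ and write $t_n=t_{n,n+1}$. One checks levelwise that any $X\in\cat L$ is the colimit of the zigzag
\[
\iota_0X_0\leftarrow\iota_1t_0X_0\to\iota_1X_1\leftarrow\iota_2t_1X_1\to\cdots.
\]
The backward arrows are the maps $\iota_nX_n\times V_{n+1}\to\iota_nX_n$. If a morphism $a$ out of $\cat L$ inverts them, then $aX\simeq\colim_n a\iota_nX_n$, naturally in $X$.
\end{remark}

\begin{example}
Retractive spaces $B\to X\to B$ form a presheaf category, and fibrewise suspension is a morphism from it to itself. The limit along its right adjoint is the category of parametrized spectra. So Proposition \ref{prop:lax} already gives a site for this $\infty$-topos.
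\end{example}

\subsection{Subdivision by posets}\label{subsec:subdivision}
For a finite nonempty set $F\subseteq\N$, let $\Delta^F$ be the nerve of $F$ with the \emph{decreasing} order, so that its initial vertex is $\max F$. For a simplicial set $K$, let $D(K)$ be the set of pairs $(F,x)$ with $x\colon\Delta^F\to K$. We order it by
\[
(F',x')\leq(F,x)\iff F\subseteq F'\text{ and $x'$ extends $x$},
\]
and we identify it with its nerve. Each element of $D(K)$ has only finitely many elements above it.

There is a natural map $\pi\colon D(K)\to K$. It sends a chain $(F_0,x_0)\leq\dots\leq(F_k,x_k)$ to the restriction of $x_0$ along $i\mapsto\max F_i$. In particular $\pi(F,x)=x(\max F)$. We write $\pi^*$ for restriction of presheaves along $\pi$, and $\pi_!$ for its left adjoint.

\begin{proposition}\label{prop:subdivision}
Let $K$ be a small category and set $D=D(K)$.
\begin{enumerate}
\item The functor $\pi_!\colon\PSh(D)\to\PSh(K)$ is a localization, generated by the maps $h_{d'}\to h_d$ such that $\pi$ inverts $d'\leq d$. Moreover, $\pi$ is cofinal.
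\item For every tail $W$ of $K$ and every $X\in\PSh(D)$, the canonical map $\pi_!(X\times\pi^*W)\to\pi_!X\times W$ is invertible.
\item We have $\PSh(D)\simeq\Sh(\Lambda_D)$, where $\Lambda_D$ is the locale whose opens are the tails of $D$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) First let $K=\Delta^n$. Then $x$ is an order-reversing function $F\to[n]$, and $\pi(F,x)$ is its least value. Let $d\in D$ and $i\leq\pi d$. We claim that the poset $\{d'\leq d:\pi d'=i\}$ is contractible. Given a finite subposet, choose $N$ larger than all the labels occurring in it and in $d$. Then
\[
d'\ \geq\ d'\cup\{(N,i)\}\ \leq\ d\cup\{(N,i)\}
\]
is a null-homotopy of its inclusion, which proves the claim. The same argument, with the empty function in place of $d$, shows that the fibre $\pi^{-1}(i)$ is contractible.

By the claim and Quillen's Theorem A, for $G\in\PSh(D)$ we have
\[
(\pi_!G)(i)\simeq\colim_{d\in\pi^{-1}(i)^\op}G(d).
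\]
So the counit of $\pi_!\dashv\pi^*$ is invertible, and the unit is invertible at any $G$ which inverts the arrows of the fibres.

Now consider the following assertion about a simplicial set $K$: the functor $\pi^*\colon\Fun(K^\op,\cat S)\to\PSh(D(K))$ is fully faithful, and its image contains every presheaf which inverts the arrows lying over degenerate edges. We have proved it for simplices. The $k$-simplices of $D(K)$ form the set $\coprod_{F_0\supseteq\dots\supseteq F_k}K_{|F_0|-1}$, so $D(-)$ preserves colimits and monomorphisms. Therefore both the source and the target of $\pi^*$ turn coproducts, pushouts along monomorphisms and sequential unions into limits of categories. A limit of fully faithful functors is fully faithful, and its image is detected componentwise. So the assertion holds for all $K$, by induction on skeleta.

This proves the first statement. It gives $\pi_!1\simeq\pi_!\pi^*1\simeq1$, which says that $\pi$ is cofinal.

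(2) Both sides preserve colimits in $X$, so let $X=h_d$ with $d=(F,x)$. If $\pi d\in W$, both sides are $h_{\pi d}$. Suppose that $\pi d\notin W$. The source is the colimit of $h_{\pi d'}$ over $S=\{d'\leq d:\pi d'\in W\}$. Let $S'\subseteq S$ consist of the pairs $(F',x')$ with $x'(i)\in W$ for all $i\in F'\setminus F$. The inclusion $S'\subseteq S$ has a left adjoint, which discards the labels $i\in F'\setminus F$ with $x'(i)\notin W$. So this inclusion is cofinal.

As $W$ is a tail which does not contain $x(\max F)$, any label $i$ with $x'(i)\in W$ exceeds $\max F$. Shifting the labels therefore identifies $S'$ with $D(K_{/x}\times_KW)$, compatibly with the maps to $K$. By the cofinality in (1), the source is the colimit of $K_{/x}\times_KW\to K\to\PSh(K)$. The right fibration $K_{/x}\to K$ corresponds to $h_{\pi d}$, so this colimit is $h_{\pi d}\times W$.

(3) Let $U_d=\{d':d'\leq d\}$. Every covering sieve of the open $U_d$ is maximal, so evaluation at $U_d$ preserves colimits of sheaves. If $d=(F,x)$ and $d'=(F',x')$, then $U_d\cap U_{d'}$ is the disjoint union of the $U_{(F\cup F',y)}$, where $y$ runs over the common extensions of $x$ and $x'$. Any open is covered by opens $U_d$, and every finite intersection of these is thus a disjoint union of such opens. By \v Cech descent, the evaluations at the $U_d$ are jointly conservative on $\Sh(\Lambda_D)$. Now apply (F1).
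\end{proof}

\subsection{A local criterion for invertibility}\label{subsec:local}
Solving lifting problems locally usually shows only that a map is $\infty$-connective. The next lemma yields invertibility.

\begin{lemma}\label{lem:local}
Let $\cat Y$ be an $\infty$-topos and let $f_0\to f_1\to\cdots$ be a sequence in the arrow category $\cat Z=\Fun(\Delta^1,\cat Y)$. Let $U_n$ be subterminal objects of $\cat Y$ with $\bigcup_{n\geq m}U_n=1$ for every $m$. Suppose that each map $f_n\times U_n\to f_{n+1}$ in $\cat Z$ factors through an invertible arrow $e_n$. Then $\colim_nf_n$ is an invertible arrow.
\end{lemma}
\begin{proof}
For an arbitrary sequence $f$ in $\cat Z$, define a sequence $\Phi f$ with a map $\Phi f\to f$ by
\[
\Phi_0f=\emptyset,\qquad\Phi_{n+1}f=\Phi_nf\amalg_{\Phi_nf\times U_n}(f_n\times U_n).
\]
The pushout maps to $f_n$, and hence to $f_{n+1}$. This construction is functorial in $f$, and it preserves colimits because colimits in $\cat Y$ are universal.

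Suppose that $f$ is $\emptyset$ before the index $m$ and constant with value $Z$ from $m$ on. Then $\Phi_nf=Z\times\bigcup_{m\leq i<n}U_i$ by induction, so $\colim\Phi f\to\colim f$ is an equivalence. Such sequences generate $\Fun(\N,\cat Z)$ under colimits. Hence $\colim\Phi f\to\colim f$ is an equivalence for every $f$.

For the sequence in the statement, we construct a factorization $\Phi f\to g\to f$ inductively. Put $g_0=\emptyset$ and
\[
g_{n+1}=g_n\amalg_{g_n\times U_n}e_n,
\]
where the pushout is formed over $f_{n+1}$, using $g_n\times U_n\to f_n\times U_n\to e_n$. The span defining $\Phi_{n+1}f$ maps to this span over $f_{n+1}$, which gives the map $\Phi_{n+1}f\to g_{n+1}$. Invertible arrows are closed under colimits and retracts in $\cat Z$. So all the $g_n$ are invertible, and so is the retract $\colim f$ of $\colim g$.
\end{proof}

\section{A Giraud theorem via sites and locales}\label{sec:main}

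\subsection{The setup}
\begin{setup}\label{setup}
We fix an $\infty$-topos $\cat X$. A \emph{presentation} is a triple $(C,\F,\lambda)$, where $\F$ is a system of tails on a small category $C$ and $\lambda\colon\PSh(C)\to\cat X$ is a localization which inverts $X\times W\to X$ for all $X$ and all $W\in\F$.

A \emph{refinement} $(C,\F,\lambda)\to(C',\F',\lambda')$ is a uniform morphism $t\colon\PSh(C)\to\PSh(C')$ with an equivalence $\lambda't\simeq\lambda$.
\end{setup}

Presentations exist, since we may take $\F=\{C\}$. We do not require $\lambda$ to be left exact, and Proposition \ref{prop:invert} makes use of this freedom. The right adjoint of $\lambda$ embeds $\cat X$ into the sheaf category $\PSh(C)_\F$.

\subsection{Statement of the main results}
\begin{theorem}\label{thm:site}
There are a small category $C$ and a system of tails $\F$ on $C$ such that $\cat X\simeq\PSh(C)_\F$. In particular, $\cat X\simeq\Sh(C,\tau)$ for a Grothendieck topology $\tau$.
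\end{theorem}

Geometrically, $\cat X$ is an intersection of open subtopoi of a presheaf $\infty$-topos.

\begin{theorem}\label{thm:locale}
There are a locale $\Lambda$ and a fully faithful functor $\cat X\to\Sh(\Lambda)$ which preserves all small limits and colimits.
\end{theorem}

We record two immediate consequences.

\begin{corollary}
Every accessible cotopological localization of a category of sheaves is the category of sheaves on some site. In particular, this holds for the category of hypersheaves on any site.
\end{corollary}

\begin{corollary}
Every $\infty$-topos $\cat X$ admits a geometric morphism $\Sh(\Lambda)\to\cat X$, with $\Lambda$ a locale, whose inverse image functor is conservative.
\end{corollary}

\subsection{The proof of the main results}

\subsubsection{Making the relations finite-valued}
\begin{proposition}\label{prop:finite}
Every presentation $(C,\F,\lambda)$ has a refinement $(C',\F',\lambda')$ such that $\lambda'$ is generated by a set of maps between finite-valued presheaves.
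\end{proposition}
\begin{proof}
Let $\lambda$ be generated by a set of maps $A_i\to B_i$. Represent them by maps $K_i\to K_i'$ of right fibrations over $C$. Any map of simplicial sets is a monomorphism followed by a trivial fibration, so we may assume that $K_i\subseteq K_i'$. Factor $\coprod_iK_i'\to C$ in the same way. After replacing $C$ by an equivalent category, we may then assume that each $K_i'$ is a simplicial subset of $C$. The $K_i$ and $K_i'$ are categories, and $A_i\to B_i$ is the map $\colim_{c\in K_i}h_c\to\colim_{c\in K_i'}h_c$.

Put $C'=D(C)$, $\F'=\{\pi^*W:W\in\F\}$ and $\lambda'=\lambda\pi_!$. This is a presentation by parts (1) and (2) of Proposition \ref{prop:subdivision}. The morphism $\pi^*$ is uniform because it preserves products, and $\lambda'\pi^*\simeq\lambda$. So $\pi^*$ is a refinement.

In $\PSh(C')$, consider the maps
\begin{equation}\label{eq:relations}
\colim_{d\in D(K_i)}h_d\longrightarrow\colim_{d\in D(K_i')}h_d.
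\end{equation}
The value of the source at $e$ is the nerve of the finite poset $\{d\in D(K_i):d\geq e\}$, and similarly for the target. The maps $D(K_i)\to K_i$ and $D(K_i')\to K_i'$ are cofinal, so $\pi_!$ sends \eqref{eq:relations} to $A_i\to B_i$. Hence $\lambda'$ is generated by the maps \eqref{eq:relations} and the maps $h_{d'}\to h_d$ which generate $\pi_!$. All these presheaves are finite-valued.
\end{proof}

\subsubsection{Making the localization left exact}
\begin{proposition}\label{prop:lex}
Every presentation $(C,\F,\lambda)$ has a refinement $t\colon(C,\F,\lambda)\to(C',\F',\lambda')$ such that $\lambda'$ is left exact and $t$ preserves finite-valued presheaves.
\end{proposition}
\begin{proof}
Order $\F$ by reverse inclusion, so that it has finite joins. The categories $\PSh(W)$, for $W\in\F$, and the restriction functors form a diagram of localizations of $\PSh(C)$. The morphism $\lambda$ induces a cocone of localizations $\PSh(W)\to\cat X$.

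By the universal property (F4), we obtain a diagram $W\mapsto\PSh(W^\lex)$, a natural transformation $j_W\colon\PSh(W)\to\PSh(W^\lex)$, and a cocone of left exact morphisms $L_W\colon\PSh(W^\lex)\to\cat X$ extending the previous cocone. The $L_W$ are localizations by Lemma \ref{lem:sym}. By Proposition \ref{prop:lax}, the lax limit of this diagram is a presentation $(C',\F',\lambda')$ with $\lambda'$ left exact.

Define $t(X)=(j_W(X|_W))_{W\in\F}$. Then $t$ preserves colimits, and
\[
\lambda't(X)=\colim_WL_Wj_W(X|_W)\simeq\lambda(X).
\]
The map $t(X\times W)\to t(X)$ is invertible on the tail $V_W$, so $t$ is uniform. It preserves finite-valued presheaves by Lemma \ref{lem:sym} and Proposition \ref{prop:lax}(1).
\end{proof}

\subsubsection{The key lemma: a resolution which splits one relation}
The two preceding steps allow us to treat a relation by a finite limit construction.

\begin{lemma}\label{lem:key}
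Let $\cat P=\PSh(C)$ and let $\lambda\colon\cat P\to\cat X$ be a left exact morphism. Let $\sigma\colon A\to B$ be a map of finite-valued presheaves which is inverted by $\lambda$. Then there are a morphism $R_\sigma\colon\cat P\to\cat P$ and a natural transformation $R_\sigma\to\id$ such that:
\begin{enumerate}
\item $\lambda R_\sigma\to\lambda$ is an equivalence;
\item the map of arrows $R_\sigma(\sigma)\to\sigma$ factors through $\id_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify morphisms $M\colon\cat P\to\cat P$ with objects of $\Fun(C,\cat P)$. The functor $M\mapsto M(A)$ has the right adjoint $Y\mapsto(c\mapsto Y^{A(c)})$. Hence the functor $M\mapsto M(\sigma)$, with values in $\Fun(\Delta^1,\cat P)$, has a right adjoint $\rho$ given by
\[
\rho(Y\to Z)(c)=Y^{A(c)}\times_{Z^{A(c)}}Z^{B(c)}.
\]
Consider the map of arrows $\id_A\to\sigma$ with components $\id_A$ and $\sigma$, and the unit $\id_{\cat P}\to\rho(\sigma)$. In $\Fun(C,\cat P)$, set
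\[
R_\sigma=\id_{\cat P}\times_{\rho(\sigma)}\rho(\id_A).
\]
Then (2) holds by adjunction.

The spaces $A(c)$ and $B(c)$ are finite, so the formula for $\rho(-)(c)$ is a finite limit, which $\lambda$ preserves. As $\lambda$ inverts $\id_A\to\sigma$, it inverts $\rho(\id_A)(c)\to\rho(\sigma)(c)$. It therefore inverts the base change $R_\sigma(h_c)\to h_c$. Passing to colimits gives (1).
\end{proof}

\subsubsection{Inverting all the relations}
If there are countably many relations, we can apply the $R_\sigma$ one after another, each of them infinitely often. In general, we let the relation treated at step $n$ depend on a parameter in a contractible poset. Tails then enforce that every relation is treated infinitely often.

\begin{proposition}\label{prop:invert}
Let $(C,\F,\lambda)$ be a presentation with $\lambda$ left exact. Let $\Sigma$ be a set of maps between finite-valued presheaves which are inverted by $\lambda$. Then there is a refinement $s\colon(C,\F,\lambda)\to(C',\F',\lambda')$ such that the sheafification $a\colon\PSh(C')\to\PSh(C')_{\F'}$ inverts $s(\sigma)$ for all $\sigma\in\Sigma$.
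\end{proposition}
\begin{proof}
\emph{Step 1: the tower.} Put $\cat P=\PSh(C)$. Let $Q$ be the poset with an element $\top$ and two elements $x_\sigma,y_\sigma$ for each $\sigma\in\Sigma$, whose only strict inequalities are
\[
x_\sigma<\top,\qquad x_\sigma<y_\sigma.
\]
Its nerve is a tree, so $Q$ and its finite powers are contractible. Each $y_\sigma$ is maximal. Using Lemma \ref{lem:key}, define a functor $q\mapsto R_q$ from $Q$ to morphisms $\cat P\to\cat P$ over $\id$, by $R_\top=\id$ and $R_{x_\sigma}=R_{y_\sigma}=R_\sigma$.

Consider the presheaf categories $\cat P_n=\Fun(Q^n,\cat P)$ and the morphisms
\[
t_n\colon\cat P_n\to\cat P_{n+1},\qquad(t_nY)(q_0,\dots,q_n)=R_{q_n}\bigl(Y(q_0,\dots,q_{n-1})\bigr).
\]
The maps $R_q\to\id$ give $\varepsilon_n\colon t_n\to p_n^*$, where $p_n\colon Q^{n+1}\to Q^n$ forgets the last coordinate. The transformation $\varepsilon_n$ becomes invertible when $\lambda$ is applied pointwise. Let $\cat L=\PSh(C')$ be the lax limit of this tower.

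Let $s_n\colon\cat P\to\cat P_n$ be the constant diagram functor. The maps $t_ns_n\to p_n^*s_n=s_{n+1}$ assemble the $s_n$ into a functor $s\colon\cat P\to\cat L$, which preserves limits and colimits.

Define $\lambda_n\colon\cat P_n\to\cat X$ by $\lambda_n(Y)=\colim_{q\in Q^n}\lambda Y(q)$. Since $Q^n$ is contractible, $\lambda_n$ is a localization and $\lambda_ns_n\simeq\lambda$. The equivalences $\lambda_{n+1}t_n\simeq\lambda_{n+1}p_n^*\simeq\lambda_n$ make the $\lambda_n$ a cocone. Proposition \ref{prop:lax} gives a localization $\lambda'\colon\cat L\to\cat X$, and $\lambda's\simeq\lambda$.

\emph{Step 2: the tails.} An upward closed subset of $Q^N$ defines a subterminal object of $\cat P_N$. For $\sigma\in\Sigma$ and $n\in\N$, let $U^\sigma_n\in\cat L$ be the subterminal object which is empty at the levels $N\leq n$ and is $\{q\in Q^N:q_n=y_\sigma\}$ at the levels $N>n$. Its structure maps are given by the $\varepsilon_N$. Put $W^\sigma_m=\bigcup_{n\geq m}U^\sigma_n$. Let $\F'$ consist of the finite intersections of the tails
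\[
V_m\quad(m\in\N),\qquad s(W)\quad(W\in\F),\qquad W^\sigma_m\quad(\sigma\in\Sigma,\ m\in\N).
\]
Then $s$ is uniform, because $s(X\times W)\simeq s(X)\times s(W)$.

We check that $\lambda'$ inverts $X\times W'\to X$ for $X\in\cat L$ and $W'\in\F'$. It suffices to treat the three kinds of generators. The tails $V_m$ are covered by Proposition \ref{prop:lax}. For $s(W)$, use that $\lambda$ inverts $X_n(q)\times W\to X_n(q)$ for all $n$ and $q$.

For $W^\sigma_m$ we may assume that $X=\iota_nY$, since these objects generate $\cat L$ under colimits. Let $N>\max(m,n)$. Let $p\colon Q^N\to Q^n$ be the projection, and let $T\subseteq Q^N$ be the level $N$ of $W^\sigma_m$. The transformations $\varepsilon$ identify the diagram $\lambda X_N$ with $\lambda Yp$. So the map $\lambda_N(X_N\times T)\to\lambda_N(X_N)$ is
\begin{equation}\label{eq:cofinal}
\colim_{q\in T}\lambda Y(pq)\longrightarrow\colim_{q\in Q^N}\lambda Y(pq).
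\end{equation}
As $T$ is upward closed, $p|_T$ is a cocartesian fibration. Each of its fibres is either $Q^{N-n}$ or the union of the upward closed subsets $\{q_i=y_\sigma\}$ of $Q^{N-n}$, for $\max(m,n)\leq i<N$. Every intersection of these subsets is a power of $Q$, so their union is contractible. Hence both $p$ and $p|_T$ are cofinal, and \eqref{eq:cofinal} is invertible. Taking the colimit over $N$ shows that $\lambda'$ inverts $X\times W^\sigma_m\to X$. Thus $(C',\F',\lambda')$ is a presentation and $s$ is a refinement.

\emph{Step 3: the relations are inverted.} Fix $\sigma\colon A\to B$ in $\Sigma$. By Remark \ref{rem:telescope}, $as(\sigma)$ is the colimit of the arrows $f_n=a\iota_ns_n(\sigma)$ in the $\infty$-topos $\cat L_{\F'}$. Put $U_n=aU^\sigma_n$. Since $a$ is a left exact morphism, $\bigcup_{n\geq m}U_n=aW^\sigma_m=1$.

Let $O\in\cat P_{n+1}$ be the subterminal object $\{q_n=y_\sigma\}$. Each $R_q$ preserves the initial object, so a levelwise comparison gives
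\[
\iota_ns_n(\sigma)\times U^\sigma_n\simeq\iota_{n+1}\bigl(t_ns_n(\sigma)\times O\bigr)\simeq\iota_{n+1}\bigl(s_{n+1}(R_\sigma\sigma)\times O\bigr).
\]
Under this identification, $f_n\times U_n\to f_{n+1}$ is obtained by applying $a\iota_{n+1}$ to
\[
s_{n+1}(R_\sigma\sigma)\times O\longrightarrow s_{n+1}(R_\sigma\sigma)\longrightarrow s_{n+1}(\sigma).
\]
By Lemma \ref{lem:key}(2), it factors through the invertible arrow $a\iota_{n+1}s_{n+1}(\id_A)$. Lemma \ref{lem:local} now shows that $as(\sigma)$ is invertible.
\end{proof}

\begin{corollary}\label{cor:step}
Every presentation $(C,\F,\lambda)$ has a refinement $t\colon(C,\F,\lambda)\to(C',\F',\lambda')$ whose right adjoint maps $\PSh(C')_{\F'}$ into the image of the right adjoint of $\lambda$.
\end{corollary}
\begin{proof}
Let $t_1$ be the refinement of Proposition \ref{prop:finite}. Its localization $\lambda_1$ is generated by a set $\Sigma$ of maps between finite-valued presheaves. Follow it by the refinement $t_2$ of Proposition \ref{prop:lex}, and then by the refinement $s$ of Proposition \ref{prop:invert} for the set $t_2(\Sigma)$. The morphism $ast_2$ inverts $\Sigma$, so it factors through $\lambda_1$. Hence, for $t=st_2t_1$, the morphism $at$ factors through $\lambda_1t_1\simeq\lambda$. Now pass to right adjoints.
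\end{proof}

\subsubsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:site}]
Start from any presentation and iterate Corollary \ref{cor:step}. We obtain presentations $(C_n,\F_n,\lambda_n)$ and refinements between them. Let $g_n\colon\PSh(C_{n+1})\to\PSh(C_n)$ be the right adjoints of the refinements, and let $r_n$ be the right adjoint of $\lambda_n$. The $r_n$ are fully faithful, $g_nr_{n+1}\simeq r_n$, and
\begin{equation}\label{eq:interleave}
g_n\bigl(\PSh(C_{n+1})_{\F_{n+1}}\bigr)\subseteq r_n(\cat X)\subseteq\PSh(C_n)_{\F_n}.
\end{equation}

Let $J$ be the set of pairs $(n,W)$ with $W\in\F_n$. Declare $(n,W)\leq(n',W')$ if $n\leq n'$ and $g_n\cdots g_{n'-1}$ maps $\PSh(C_{n'})_{W'}$ into $\PSh(C_n)_W$. This poset is directed, because the refinements are uniform and each $\F_n$ is closed under finite intersections.

The full subcategories $\PSh(C_n)_W\simeq\PSh(W)$ form a subdiagram of the $J^\op$-indexed diagram $(n,W)\mapsto\PSh(C_n)$. The projection $J\to\N$ is cofinal. So the limit of this subdiagram is the full subcategory of $\lim_n\PSh(C_n)$ spanned by the sequences $(X_n)$ with $X_n\in\PSh(C_n)_{\F_n}$ for all $n$. By \eqref{eq:interleave}, these are exactly the sequences with $X_n\in r_n(\cat X)$ for all $n$. Hence
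\[
\cat X\simeq\lim_{(n,W)\in J^\op}\PSh(W).
\]

The transition functors are restrictions of right adjoints to reflective subcategories, so they have left adjoints. As $J$ is directed, there is a cofinal monotone map to $J$ from the poset of its finite subsets, constructed by induction on their size. After reindexing along this map, the indexing poset has finite joins. Proposition \ref{prop:lax}(2) now identifies the limit with a category $\PSh(C)_\F$. The last assertion is Remark \ref{rem:tails}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:locale}]
Write $\cat X=\PSh(C)_\F$ by Theorem \ref{thm:site}. Put $D=D(C)$, $\F'=\{\pi^*W:W\in\F\}$ and $\cat Y=\PSh(D)_{\F'}$. Let $\Lambda$ be the sublocale of $\Lambda_D$ which is the intersection of the opens in $\F'$. By Proposition \ref{prop:subdivision}(3), Remark \ref{rem:tails} and (F5), left exact morphisms out of $\cat Y$ correspond to frame maps on the opens of $\Lambda_D$ which send each element of $\F'$ to $1$. Hence $\cat Y\simeq\Sh(\Lambda)$.

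The functor $\pi^*\colon\PSh(C)\to\PSh(D)$ is fully faithful and preserves limits and colimits. For $G\in\cat X$, $W\in\F$ and $X\in\PSh(D)$, Proposition \ref{prop:subdivision}(2) gives
\[
\Map(X\times\pi^*W,\pi^*G)\simeq\Map(\pi_!X\times W,G)\simeq\Map(\pi_!X,G)\simeq\Map(X,\pi^*G).
\]
So $\pi^*$ restricts to a fully faithful functor $\cat X\to\cat Y$ which preserves limits. Moreover, $\pi^*$ sends the maps $Z\times W\to Z$, which generate the sheafification of $\PSh(C)$, to maps inverted by the sheafification of $\PSh(D)$. It therefore commutes with sheafification, and so $\cat X\to\cat Y$ preserves colimits.
\end{proof}

\subsection{An application: t-structures and sheaves of spectra on locales}\label{subsec:application}
We index t-structures cohomologically. We say that a stable category $\cat A$ has a \emph{Grothendieck t-structure} if $\cat A\simeq\Sp(\cat C)$, with $\cat A_{\leq0}\simeq\cat C$, for a Grothendieck prestable category $\cat C$. Equivalently, $\cat A$ is presentable and the t-structure is accessible, right complete and compatible with filtered colimits \cite[\S C.1]{SAG}. There are two main classes of examples.
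\begin{itemize}
\item The stable categories underlying the t-dg-categories of \cite[Setup 3.1.1]{GRG}. By \cite[Theorem 3.2.1]{GRG}, these are t-exact localizations of derived categories of nonpositive dg-categories. They include the derived category of any Grothendieck abelian category.
\item Any presentable stable category, with $\cat A_{\leq0}=\cat A$. This covers all well generated dg-categories.
\end{itemize}

The category $\Sp(\Sh(\Lambda))$ of sheaves of spectra on a locale has a standard t-structure \cite[\S1.3.2]{SAG}. A spectrum object $(X_n)_{n\geq0}$ lies in degrees $\geq1$ if $X_0$ is terminal, and in degrees $\leq0$ if $X_n$ is connected for all $n\geq1$. The heart is the category of abelian sheaves on $\Lambda$.

\begin{theorem}\label{thm:tstructures}
Let $\cat A$ be a stable category with a Grothendieck t-structure. There are a locale $\Lambda$ and a fully faithful t-exact functor $\cat A\to\Sp(\Sh(\Lambda))$ which preserves all small limits and colimits.
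\end{theorem}
\begin{proof}
By \cite[Theorem C.2.4.1]{SAG}, $\cat C=\cat A_{\leq0}$ is an accessible left exact localization of the category $\cat M$ of connective modules over a connective ring spectrum. Let $L\colon\cat M\to\cat M$ be the localization endofunctor. If $E$ is the category of finitely generated free modules, then $\cat M\subseteq\PSh(E)$ is the subcategory of presheaves which preserve finite products. It contains the representables and is closed under limits and sifted colimits.

Choose a regular cardinal $\kappa$ such that $L$ preserves $\kappa$-filtered colimits. Let $\Sigma$ be the set of units $N\to LN$ with $N\in\cat M$ being $\kappa$-compact. Let $a\colon\PSh(E)\to\cat X$ be the left exact localization given by (F2).

The maps in $\Sigma$ and their iterated diagonals lie in $\cat M$ and are inverted by $L$. The same holds for their base changes along maps from representables. An arbitrary base change in $\PSh(E)$ is a colimit of such base changes. Hence $\cat C\subseteq\cat X$. For any $N\in\cat M$, the unit $N\to LN$ is a filtered colimit of maps in $\Sigma$, so $aN\simeq LN$. It follows that the inclusion $\cat C\subseteq\cat X$ preserves limits and sifted colimits. By Theorem \ref{thm:locale}, we get a fully faithful functor $v\colon\cat C\to\Sh(\Lambda)$ with these two properties.

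Applying $v$ levelwise to spectrum objects gives a fully faithful functor $\cat A\to\Sp(\Sh(\Lambda))$. It preserves limits, so it is exact. It preserves filtered colimits, since these are computed levelwise on both sides. So it preserves all colimits.

An object $(M_n)$ of $\cat A$ lies in $\cat A_{\geq1}$ if and only if $M_0\simeq0$, and then $vM_0$ is terminal. If $(M_n)$ lies in $\cat A_{\leq0}$, then $M_{n+1}$ is the suspension of $M_n$ in $\cat C$. It is thus the colimit of a simplicial object, the bar construction, whose zeroth term is $0$. So $vM_{n+1}$ is the colimit of a simplicial object with terminal zeroth term, and it is connected. This proves t-exactness.
\end{proof}

\begin{corollary}
Every Grothendieck abelian category $\mathfrak G$ is equivalent to a full subcategory of the abelian sheaves on a locale which is closed under limits, colimits and extensions. The embedding extends to a fully faithful t-exact functor from the unbounded derived category of $\mathfrak G$ to sheaves of spectra on that locale.
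\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:tstructures} to the derived category of $\mathfrak G$ and restrict to the hearts. The restriction is exact. It preserves products and coproducts, which are obtained by applying $H^0$ to those of the stable categories. Its image is closed under extensions, because extensions in either heart are classified by maps $M\to N[1]$.
\end{proof}

\end{document}
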